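\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\Ap}{\mathscr{A}_{\mathrm{per}}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\Ot}{\widetilde{\mathscr{O}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\conv}[1]{(\!\{#1\}\!)}
\newcommand{\pole}[1]{(\!(#1)\!)}
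\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Diffc}{\mathsf{Diffc}}
\newcommand{\St}{\mathsf{St}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\title{Stokes structure of parabolic and holonomic difference modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a Riemann--Hilbert correspondence for difference modules over $\C\conv{t}$ relative to an arbitrary parabolic germ of diffeomorphism. For the germ $t/(1+t)$ it is Shamoto's correspondence for wild difference modules. We then prove a global correspondence for all holonomic difference modules on the affine line. Neither result imposes a condition on the singularities.
\end{abstract}
\maketitle

\section{Introduction}
This paper gives two extensions of the Riemann--Hilbert correspondence for wild difference modules. That correspondence, due to Shamoto \cite{Sh2}, classifies germs at infinity of linear difference equations for the translation $s\mapsto s+1$ by filtered sheaves on a circle. It builds on the mild case \cite{Sh1} and is modelled on the Deligne--Malgrange theorem \cite{DMR}.

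In \S\ref{Ipar} and \S\ref{Isto} we replace the translation by any parabolic germ. In \S\ref{Ihol} we replace germs of equations by holonomic modules on the whole affine line.

\subsection{Parabolic difference modules}\label{Ipar}
Let $K=\C\conv{t}$ be the field of convergent Laurent series. Let $\phi$ be a germ of biholomorphism of $(\C,0)$, and write $\phi^*f=f\circ\phi$. A \emph{difference module} over $(K,\phi)$ is a finite-dimensional $K$-vector space $\M$ with an additive bijection $\psi$ such that $\psi(fv)=\phi^*(f)\psi(v)$. These modules form a category $\Diffc(\phi)$.

The germ $\phi$ is \emph{parabolic} if $\phi'(0)$ is a root of unity and no iterate of $\phi$ is the identity. With $t=s^{-1}$, the translation is the parabolic germ $t/(1+t)$. It is a very special one: parabolic germs have infinite-dimensional moduli \cite{Ec,Vo}, and most of them do not embed in a flow.

\subsection{Stokes structure}\label{Isto}
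Suppose first that $\phi(t)=t+at^{k+1}+\cdots$ with $a\neq0$. The space of orbits of $\phi$ is a necklace of $2k$ spheres, glued near their poles by the horn maps. The invariant functions that are meromorphic at the poles form a sheaf $\Ap$ on the circle of directions. We filter $\Ap$-modules by the exponents
\[
\lambda\Bigl(\sigma\log t+\frac{\rho}{2}(\log t)^2\Bigr)+\sum_{q\in\Q\cap(0,k]}c_qt^{-q}\qquad(\lambda\in\Q,\ c_q\in\C),
\]
where $\sigma+\rho\log t$ is the singular part of the Fatou coordinate. Let $\St(\phi)$ be the category of locally free $\Ap$-modules with a locally split filtration of this kind. For a general parabolic germ we use the equivariant objects attached to an iterate.

\begin{theorem}[Theorems \ref{main} and \ref{root}]\label{A}
For every parabolic germ $\phi$, taking tempered solutions gives an equivalence of tensor categories
\[\RH\colon\Diffc(\phi)\longrightarrow\St(\phi).\]
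\end{theorem}

The main theorem of \cite{Sh2} is the case $\phi=t/(1+t)$; see Remarks \ref{sameSt} and \ref{sameRH}. Our proof does not use that case. Germs with $|\phi'(0)|\neq1$ are linearizable and lead to $q$-difference modules \cite{PR,RSZ}. So the only germs of infinite order that remain are those whose multiplier is an irrational rotation.

\subsection{Holonomic difference modules}\label{Ihol}
Now let $\phi$ be the translation, and put $u=e^{2\pi is}$. Let $\D=\C[s]\langle\psi,\psi^{-1}\rangle$, with $\psi s=(s+1)\psi$. A $\D$-module $M$ is \emph{holonomic} if it is finitely generated and $\C(s)\otimes_{\C[s]}M$ is finite-dimensional. These are the Mellin transforms of the holonomic $\mathscr D$-modules on $\mathbb G_m$. They may have $\C[s]$-torsion and infinitely many singular points.

\begin{theorem}[Theorem \ref{global}]\label{B}
The category of holonomic $\D$-modules is equivalent to the category of pairs $(N,\LL)$, where $N$ is a finitely generated $\C[u^{\pm1}]$-module and
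\[\LL\subset\Ap\otimes_{\C[u^{\pm1}]}N\]
is a Stokes-filtered submodule, with equality outside the two real directions. The pair attached to $M$ has $\LL=\RH(K\otimes_{\C[s]}M)$.
\end{theorem}

As a consequence we classify all difference modules over $\C(s)$ (Corollary \ref{rational}). This is a categorical form of Birkhoff's generalized Riemann problem; for earlier work on that problem see \cite{Bi,BT,Im,PS}.

Theorem \ref{B} is the additive counterpart of a correspondence that Kontsevich and Soibelman stated for $q$-difference equations. Bridgeland and van der Put \cite{BP} prove the $q$-difference statement for modules without singularities on $\C^*$ and for modules over $\C(z)$, and leave holonomic modules aside. The shape of our data owes much to Herrad\'on Cueto \cite{HC}, who describes a holonomic difference module near one orbit by a module with two lattices.

We do not treat several variables. Nor do we compute $(N,\LL)$ from the Stokes data of the $\mathscr D$-module on $\mathbb G_m$.

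\subsection{Method}
The notion of a Stokes-filtered $\Ap$-module, and the growth condition on vertical strips, are adapted from \cite{Sh1,Sh2}. The analytic input of \cite{Sh2} is the quadrant theorem \cite{BT,Im,PS}. That theorem concerns coefficients that are meromorphic at $s=\infty$, which ours are not when written in a Fatou coordinate.

We show instead that a system of slope zero on a half-plane is the time-one map of a differential system (Proposition \ref{flow}). The formal version of this idea is known; see \cite{Mo}. The remaining slopes are handled by a triangularization, together with a Gauss factorization as in \cite[Ch.~11]{PS} and \cite{Sh2}.

\subsection{Outline of the paper}
Stokes filtrations are introduced in \S\ref{S2}. Theorem \ref{A} is deduced in \S\ref{S3} from one technical theorem, and Theorem \ref{B} is proved in \S\ref{S4}. The technical theorem is proved in \S\ref{S5}.

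\subsection{Notation}
Let $S^1$ be the circle of directions at $t=0$, and let $\Ot$ be the sheaf on $S^1$ of germs of holomorphic functions on sectors. A germ is \emph{moderate} if it is $O(|t|^{-n})$ for some $n$, and \emph{flat} if it is $O(|t|^{n})$ for all $n$, on some sector around its direction. These germs form subsheaves $\A^{\leqslant0}$ and $\A^{<0}$, and $H^0(S^1,\A^{\leqslant0})=K$. Asymptotic expansions are uniform on closed subarcs. For invertible matrices we put $G[A]=(\phi^*G)^{-1}AG$.

\section{Stokes filtration}\label{S2}
Until \S\ref{Sroot} we assume that $\phi(t)=t+at^{k+1}+\cdots$, with $a\ne0$ and $k\geq1$. Then $\phi^*$ acts on $\Ot$, $\A^{\leqslant0}$ and $\A^{<0}$.

\subsection{Periodic functions}
\subsubsection{Fatou coordinates}
A direction is \emph{horizontal} if $at^k$ is real along it. It is then \emph{attracting} if $at^k<0$ and \emph{repelling} if $at^k>0$. The $2k$ horizontal directions cut $S^1$ into open arcs, which we call \emph{chambers}. The midpoint of a chamber is its \emph{vertical} direction. For a horizontal direction $x$, let $P_x$ be the union of $x$ and the two adjacent chambers.

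We use the following classical facts; see \cite[\S21]{IY} and \cite[\S3]{KMRR}. There are unique $\sigma\in t^{-1}\C[t^{-1}]$, $\rho\in\C$ and $\hat h\in t\C\jump{t}$ such that
\[\hat s=\sigma+\rho\log t+\hat h\quad\text{satisfies}\quad\phi^*\hat s=\hat s+1.\]
The leading term of $\sigma$ is $-1/(kat^k)$. For each horizontal $x$ and each branch of $\log t$ on $P_x$, there is a unique $s\in\Ot(P_x)$ such that $\phi^*s=s+1$ and $s-\sigma-\rho\log t$ has asymptotic expansion $\hat h$. We call $s$ a \emph{Fatou coordinate} and put $u=e^{2\pi is}$.

If $x$ is attracting, then in the coordinate $s$ the arc $P_x$ is $|\arg s|<\pi$, and $x$ is the positive real direction. Replacing $(\phi,s)$ by $(\phi^{-1},-s)$ exchanges attracting and repelling directions. It does not change the sheaves defined below.

\subsubsection{Continuation of solutions}\label{cont}
Let $I$ be a chamber and $x\in I$, or let $x$ be horizontal and $I=P_x$. If $A\in\GL_r(\Ot(I))$, then every solution of
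\begin{equation}\label{eq}
\phi^*y=Ay
\end{equation}
near $x$ extends uniquely to a solution on $I$. Indeed, \eqref{eq} reads $y(s+1)=A(s)y(s)$, and it continues $y$ along horizontal lines from any sector around $x$. We use this continuation without further mention.

In particular, the invariant germs at a horizontal direction are the holomorphic functions of $u\in\C^*$. On a chamber, let $w$ be whichever of $u^{\pm1}$ is flat. The invariant germs there are the holomorphic functions of $w$ on a punctured disc. Two Fatou coordinates on a chamber differ by a bounded invariant function, hence by an element of $\C\{w\}$. So the field $\C\conv{w}$ does not depend on the choice.

\begin{definition}
The subsheaf of rings $\Ap\subset\Ot$ has stalk $\C[u^{\pm1}]$ at each horizontal direction and stalk $\C\conv{w}$ at each point of a chamber.

A germ at a vertical direction is \emph{tempered} if there is a constant $C$ such that, for every $b$, the germ is $O(e^{C|s|})$ on the vertical half-strip $|\re s|\le b$.
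\end{definition}

Temperedness does not depend on the Fatou coordinate. Tempered germs form a ring that contains the moderate germs. An invariant germ is tempered if and only if it lies in $\C\conv{w}$. If $A^{\pm1}$ are moderate, a solution of \eqref{eq} is tempered as soon as it is $O(e^{C|s|})$ on one vertical half-strip of width one.

\subsection{Index sheaf}
Let $\mathscr O_{\log}\subset\Ot$ be the sheaf of germs that are $O(|\log t|)$. Put $\ell=\sigma\log t+\frac\rho2(\log t)^2$.

\begin{definition}
The subsheaf $\I\subset\Ot/\mathscr O_{\log}$ consists locally of the classes of the finite sums
\begin{equation}\label{exp}
\fa=\lambda\ell+c\sigma+\sum_{q\in\Q\cap(0,k)}c_qt^{-q}\qquad(\lambda\in\Q,\ c,c_q\in\C).
\end{equation}
For a local section $\fa$ of $\I$ we put $\A^{\leqslant\fa}=e^{\fa}\A^{\leqslant0}$.
\end{definition}

Replacing $\log t$ by $\log t+2\pi i$ adds $2\pi i\sigma$ to the class of $\ell$, so $\I$ is a local system. Choose a branch of $\log t$ and a Fatou coordinate for that branch. For $\fa$ as in \eqref{exp}, set
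\[
E_\fa=\exp\Bigl(\lambda L+cs+\sum c_qt^{-q}\Bigr),\qquad L=s\log t-\frac\rho2(\log t)^2 .
\]
Then $E_\fa$ generates $\A^{\leqslant\fa}$, and we have $E_{\fa+\fb}=E_\fa E_\fb$ and $E_{2\pi i\sigma}=u$.

\begin{lemma}\label{E}
The functions $E_\fa$ have the following properties.
\begin{enumerate}
\item $E_\fa$ is tempered.
\item $t^{-\lambda}\phi^*E_\fa/E_\fa$ has an asymptotic expansion in $\C\jump{t^{1/p}}$, for some $p$, with nonzero constant term.
\item Another choice of branch and Fatou coordinate multiplies $E_\fa$ by a nonzero constant plus a flat function.
\item Let $x$ lie in a chamber and let $g\in(\Ap)_x$. If $gE_\fa$ is moderate at $x$, then it is a constant plus a flat function.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On a vertical strip we have
\[\re(s\log t)=\re s\,\log|t|-\im s\,\arg t=O(|s|),\]
and the other terms of $\log E_\fa$ are also $O(|s|)$.

(2) Put $\eta=\log(\phi(t)/t)\in t^k\C\{t\}$. Then
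\[\phi^*L-L=\log t+(s-\rho\log t+1)\eta-\tfrac\rho2\eta^2,\]
and the terms after $\log t$ have an expansion in $\C\jump t$. Moreover $\phi^*t^{-q}-t^{-q}$ lies in $t^{k-q}\C\{t\}$.

(3) Two Fatou coordinates for the same branch differ by a flat function. If $\log t$ is replaced by $\log t+2\pi i$, then $s$ changes by a constant and $L$ changes by $2\pi is$ plus a constant. At the same time the coefficient $c$ of the class $\fa$ becomes $c-2\pi i\lambda$.

(4) We may assume $g\neq0$. Then $g=\gamma u^n(1+f)$ with $\gamma\in\C^*$ and $f$ flat. Hence $gE_\fa=\gamma E_\fb(1+f)$, where $\fb=\fa+2\pi in\sigma$. If $\fb=0$ we are done. Otherwise the leading term of $\re\fb$ is a nonzero multiple of $|t|^{-q}\cos(q\arg t+\beta)$ for some $q>0$, possibly times $\log|t|$. Such a term changes sign at each of its zeros in $\arg t$. Since $E_\fb$ is moderate around $x$, this term is negative at $x$. Thus $E_\fb$ is flat.
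\end{proof}

\subsection{Stokes-filtered modules}
\begin{definition}\label{DefSt}
A \emph{Stokes-filtered $\Ap$-module} is an $\Ap$-module $\LL$ with subsheaves $\LL_{\leqslant\fa}$, indexed by the local sections $\fa$ of $\I$ and compatible with restriction, that satisfies the following condition. Near each point there are a finite basis $(e_j)$ of $\LL$ and sections $\fa_j$ of $\I$ such that, for all $\fa$,
\[
\LL_{\leqslant\fa}=\bigoplus_j\bigl(\Ap\cap\A^{\leqslant\fa-\fa_j}\bigr)e_j .
\]
Such a basis is called \emph{adapted}, with \emph{exponents} $\fa_j$. Morphisms are the $\Ap$-linear maps that preserve the filtrations. The resulting category is $\St(\phi)$.
\end{definition}

The tensor product is filtered by $\sum_\fb\LL_{\leqslant\fb}\otimes\LL'_{\leqslant\fa-\fb}$. The tensor product of two adapted bases is then adapted.

\begin{remark}\label{sameSt}
For the translation we have $\sigma=s$, $\rho=0$ and $\ell=-s\log s$. So $\Ap$ and $\I$ are the sheaves of \cite{Sh2}.

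Each stalk of $\Ap\cap\A^{\leqslant\fa}$ is generated over $\Ap\cap\A^{\leqslant0}$ by the monomials $u^n$ that it contains. This is clear in a chamber. At a horizontal direction, each term of a Laurent polynomial $g$ is a linear combination of real translates $g(s+\tau)$, and $\A^{\leqslant\fa}$ is stable under translations.

Hence giving an adapted basis amounts to giving a local filtered splitting $\Ap\otimes\operatorname{gr}\LL\simeq\LL$ and a homogeneous basis of $\operatorname{gr}\LL$. So $\St(\phi)$ is Shamoto's category $\St^{\mathrm{wild}}(\Ap)$.
\end{remark}

\section{Riemann--Hilbert correspondence}\label{S3}
\subsection{Tempered solutions}
Let $\M\in\Diffc(\phi)$. A \emph{solution} of $\M$ is a local section of $\Ot\otimes_K\M$ fixed by $\phi^*\otimes\psi$. In a basis of $\M$, solutions are the vectors satisfying \eqref{eq} for some $A\in\GL_r(K)$.

\begin{definition}
A solution at $x\in S^1$ is \emph{tempered} if, for each chamber whose closure contains $x$, its continuation to the vertical direction of that chamber has tempered components. We write $\RH(\M)$ for the sheaf of tempered solutions, and we put
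\[\RH(\M)_{\leqslant\fa}=\RH(\M)\cap(\A^{\leqslant\fa}\otimes_K\M).\]
\end{definition}

\begin{remark}\label{sameRH}
For the translation, the equation continues every solution to a domain of the kind used to define the sheaf $\mathscr P$ of \cite{Sh2}. Temperedness is the growth condition that defines $\mathscr Q\subset\mathscr P$ there. So $\RH$ is the functor of \cite{Sh2}.
\end{remark}

\subsection{A technical result}
We call a solution matrix $Y$ of \eqref{eq} \emph{adapted at $x$} if both of the following hold.
\begin{itemize}
\item $Y=F\diag(E_{\fa_1},\dots,E_{\fa_r})$, with $F\in\GL_r(\A^{\leqslant0}_x)$ and $\fa_j\in\I_x$.
\item The continuations of $Y$ and $Y^{-1}$ are tempered in each chamber whose closure contains $x$.
\end{itemize}
The next theorem is proved in \S\ref{S5}.

\begin{theorem}\label{lift}
For every $A\in\GL_r(K)$ and every $x\in S^1$, the equation \eqref{eq} has a solution matrix adapted at $x$.
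\end{theorem}

\begin{proposition}\label{basis}
The columns of a solution matrix adapted at $x$ form an adapted basis of $\RH(\M)$ near $x$, with exponents $\fa_j$. Hence $\RH$ is a tensor functor from $\Diffc(\phi)$ to $\St(\phi)$.
\end{proposition}
\begin{proof}
Let $y$ be a solution at a direction near $x$. Then $g=Y^{-1}y$ is invariant. Since $Y^{\pm1}$ are tempered, $y$ is tempered if and only if $g$ is, that is, if and only if $g\in\Ap^r$. Since $F^{\pm1}$ are moderate, $y$ lies in $\A^{\leqslant\fa}\otimes\M$ if and only if $g_jE_{\fa_j}\in\A^{\leqslant\fa}$ for all $j$. This proves the first assertion. The second follows from Theorem \ref{lift}, because a Kronecker product of adapted matrices is adapted.
\end{proof}

\subsection{The inverse functor}
For $\LL\in\St(\phi)$, let $\V(\LL)\subset\Ot\otimes_{\Ap}\LL$ be the $\A^{\leqslant0}$-submodule generated by all the subsheaves $E_\fa^{-1}\LL_{\leqslant\fa}$. It is functorial in $\LL$.

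If $(e_j)$ is an adapted basis, then $\V(\LL)$ is locally free with frame $(E_{\fa_j}^{-1}e_j)$. This is immediate from Definition \ref{DefSt}. By Lemma \ref{E}(2), the operator $\phi^*\otimes1$ restricts to an automorphism of $\V(\LL)$.

We recall the Malgrange--Sibuya theorem \cite{Ma,Si} in the form that we need. Every $1$-cocycle on $S^1$ with values in $1+\mathrm{Mat}_r(\A^{<0})$ has trivial class in $H^1(S^1,\GL_r(\A^{\leqslant0}))$.

\begin{proposition}\label{free}
The $\A^{\leqslant0}$-module $\V(\LL)$ is globally free.
\end{proposition}
\begin{proof}
Cover $S^1$ cyclically by small arcs $U_i$, such that only consecutive arcs meet and each overlap lies in a chamber. On each $U_i$ choose a Fatou coordinate and an adapted basis. This gives frames of $\V(\LL)$, with transition matrices $g_i\in\GL_r(\A^{\leqslant0}(U_i\cap U_{i+1}))$.

Each entry of $g_i^{\pm1}$ is moderate. It is also the product of a section of $\Ap$ and a quotient of two functions $E_\fa$. By Lemma \ref{E}(3) and (4), it is a constant plus a flat function. So $g_i=g_i^0+(\text{flat})$ with $g_i^0\in\GL_r(\C)$.

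The matrices $g_i^0$ define a local system on $S^1$. Choose a logarithm of its monodromy. The branches of the corresponding matrix power of $t$ give $H_i\in\GL_r(\A^{\leqslant0}(U_i))$ with $g_i^0=H_iH_{i+1}^{-1}$. After multiplying the frames by the $H_i$, the transition matrices become $H_i^{-1}g_iH_{i+1}=1+(\text{flat})$. The Malgrange--Sibuya theorem now applies.
\end{proof}

\begin{theorem}\label{main}
The functor $\RH\colon\Diffc(\phi)\to\St(\phi)$ is an equivalence. A quasi-inverse is $\LL\mapsto\bigl(H^0(S^1,\V(\LL)),\phi^*\otimes1\bigr)$.
\end{theorem}
\begin{proof}
Let $\LL=\RH(\M)$. By Proposition \ref{basis} we have $\Ot\otimes_{\Ap}\LL=\Ot\otimes_K\M$, and $\V(\LL)$ is generated locally by the columns of $F$. So $\V(\LL)=\A^{\leqslant0}\otimes_K\M$. Its module of global sections is $\M$, with its operator $\psi$.

Conversely, let $\LL\in\St(\phi)$ and $\M=H^0(S^1,\V(\LL))$. By Proposition \ref{free}, $\M$ is a difference module and $\V(\LL)=\A^{\leqslant0}\otimes_K\M$. Thus $\Ot\otimes_{\Ap}\LL=\Ot\otimes_K\M$, and $\LL$ consists of solutions of $\M$. The matrix $Y$ of an adapted basis of $\LL$ at $x$ has the form $F\diag(E_{\fa_j})$, with $F\in\GL_r(\A^{\leqslant0}_x)$.

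If $x$ is vertical, then $Y^{\pm1}$ are tempered by Lemma \ref{E}(1). For general $x$, let $J$ be a chamber whose closure contains $x$. The sheaf $\LL|_J$ is locally free over the constant sheaf of fields $\C\conv w$, so it is constant. Hence the continuation of $Y$ differs from an adapted basis at the vertical direction of $J$ by an element of $\GL_r(\C\conv w)$. Again $Y^{\pm1}$ are tempered.

So $Y$ is adapted at $x$. By Proposition \ref{basis}, $\LL=\RH(\M)$ as filtered sheaves. Both identifications are natural.
\end{proof}

\subsection{Arbitrary parabolic germs}\label{Sroot}
Let $\phi'(0)$ have order $m$, and suppose that $\chi=\phi^m$ is not the identity. Form $\Ap$ and $\I$ for $\chi$. The germ $\phi$ rotates $S^1$, and $\phi^*$ acts on $\Ot$ over this rotation.

Since $\phi$ commutes with $\chi$, uniqueness shows that $\phi^*$ sends Fatou coordinates of $\chi$ to Fatou coordinates plus constants. So it preserves $\Ap$ and temperedness.

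It also preserves $\I$. Indeed, $\phi^*\log t=\log t+\eta$ with $\eta\in\C\{t\}$, so $\phi^*\ell\equiv\ell+\sigma\eta$ modulo $\mathscr O_{\log}$; and $\phi^*t^{-q}\in t^{-q}\C\{t\}$.

Finally, $\chi^*$ acts trivially on $\Ap$, and also on $\I$ by the computation in Lemma \ref{E}(2). Thus $\Z/m$ acts on $(S^1,\Ap,\I)$. We define $\St(\phi)$ to be the category of $\Z/m$-equivariant objects of $\St(\chi)$.

\begin{theorem}\label{root}
The functor $(\M,\psi)\mapsto\bigl(\RH(\M,\psi^m),\phi^*\otimes\psi\bigr)$ is an equivalence of tensor categories $\Diffc(\phi)\to\St(\phi)$.
\end{theorem}
\begin{proof}
The operator $\phi^*\otimes\psi$ preserves the tempered solutions of $(\M,\psi^m)$ and is compatible with their filtration. Its $m$-th power is the identity on them. So the functor is well defined.

Conversely, let $\gamma$ generate an action of $\Z/m$ on $\LL\in\St(\chi)$. Then $\phi^*\otimes\gamma$ preserves $\V(\LL)$, and its $m$-th power is $\chi^*\otimes1$. It therefore makes $H^0(S^1,\V(\LL))$ an object of $\Diffc(\phi)$. The natural isomorphisms of Theorem \ref{main} respect these operators.
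\end{proof}

\begin{example}
Let $\phi'(0)=1$, and let $\M=K\,dt$ with $\psi=\phi^*$. On each $P_x$ the form $ds$ is an adapted basis of exponent $0$. On a chamber, the transition function $ds'/ds\in1+w\C\{w\}$ is the derivative of the horn map. So $\M$ is trivial exactly when all horn maps are translations. This is the classical condition for $\phi$ to embed in a flow.
\end{example}

\section{Holonomic difference modules}\label{S4}
In this section $\phi$ is the translation and $K=\C\conv{s^{-1}}$. There are two chambers: $J_0$, on which $u\to0$, and $J_\infty$, on which $u\to\infty$. We write $\LL_\pm$ for the stalks of $\LL$ at the directions $s\to\pm\infty$.

\subsection{Global Stokes structures}
\begin{definition}
A \emph{global Stokes structure} is a pair $(N,\LL)$. Here $N$ is a finitely generated $\C[u^{\pm1}]$-module, and $\LL\in\St(\phi)$ is given with an injection $\LL\to\Ap\otimes_{\C[u^{\pm1}]}N$ of $\Ap$-modules that is bijective on $J_0\cup J_\infty$. A morphism is a linear map $N\to N'$ that induces a morphism $\LL\to\LL'$ in $\St(\phi)$.
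\end{definition}

Thus $\LL_+$ and $\LL_-$ are free submodules of finite codimension in $N$.

\begin{theorem}\label{global}
The category of holonomic $\D$-modules is equivalent to the category of global Stokes structures. The structure attached to $M$ has $\LL=\RH(K\otimes_{\C[s]}M)$, and $N$ is the module of invariant sections of $\mathscr O_\C\otimes_{\C[s]}M$ that are tempered in both chambers.
\end{theorem}

The theorem is the combination of Propositions \ref{G1} and \ref{G2} below. Both use the following form of GAGA.

Let $\Sigma\subset\mathbb P^1$ be finite and nonempty. Let $\mathcal G$ be a coherent analytic sheaf on $\mathbb P^1\setminus\Sigma$, with a frame on a punctured neighbourhood of each point of $\Sigma$. Consider the global sections of $\mathcal G$ whose coordinates in these frames are meromorphic at $\Sigma$. They form a finitely generated module over the ring of regular functions on $\mathbb P^1\setminus\Sigma$. Its analytification is $\mathcal G$, and at each point of $\Sigma$ it has the same span as the frame over the meromorphic germs. Every finitely generated module is recovered from its analytification in this way.

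\subsection{Analytic models}
A basis of $\M\in\Diffc(\phi)$ generates a free sheaf $\mathcal E$ on $\{|s|>R\}$, for $R$ large. Its germ at infinity does not depend on the basis and carries an action of $\psi$.

An \emph{analytic model} is a triple $(\mathcal F,\M,\iota)$ consisting of:
\begin{itemize}
\item a coherent $\mathscr O_\C$-module $\mathcal F$, equivariant under the translation;
\item a module $\M\in\Diffc(\phi)$;
\item the germ at infinity of an equivariant map $\iota\colon\mathcal E\to\mathcal F$ that is bijective where $|\im s|$ is large.
\end{itemize}
Since $\{|s|>R\}$ is connected, $\iota$ is injective and its cokernel has discrete support. Morphisms of models are pairs of maps compatible with $\iota$.

\begin{proposition}\label{G1}
The functor $M\mapsto(\mathscr O_\C\otimes M,K\otimes M,\mathrm{can})$ is an equivalence from holonomic $\D$-modules to analytic models.
\end{proposition}
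\begin{proof}
Let $M$ be holonomic. Choose $m_1,\dots,m_r\in M$ that form a basis of $\C(s)\otimes M$. Choose a finitely generated $\C[s]$-submodule $M^0$ that contains them and generates $M$ over $\D$. The submodules $M^0$, $\psi M^0$ and $\bigoplus\C[s]m_j$ are finitely generated and have the same generic fibre. So their localizations agree outside a finite set $Z$.

Applying $\psi^n$, we see that $\psi^nM^0$ and $\psi^{n+1}M^0$ agree at a point $z$ whenever $z+n\notin Z$. On a bounded open set, $M=\sum_n\psi^nM^0$ therefore agrees with a finite partial sum, so $\mathscr O_\C\otimes M$ is coherent (compare \cite[\S2.1]{HC}). Outside $Z+\Z$, the module $M$ agrees with $\bigoplus\C[s]m_j$. Hence we obtain an analytic model.

Conversely, given a model, put
\[
M=\{f\in H^0(\C,\mathcal F)\mid\text{the germ of $f$ at infinity lies in }\iota(\M)\}.
\]
This is a $\D$-module. For large $R$, let $\mathcal F_R\subset\mathcal F$ be the coherent subsheaf equal to $\mathcal F$ on $|s|\le R$ and to $\iota(\mathcal E)$ on $|s|>R$. By GAGA, $M_R=M\cap H^0(\C,\mathcal F_R)$ is finitely generated over $\C[s]$, and
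\[\mathscr O_\C\otimes M_R=\mathcal F_R,\qquad K\otimes M_R=\M.\]
Since $M=\bigcup_RM_R$, we get $\mathscr O_\C\otimes M=\mathcal F$ and $K\otimes M=\M$.

The functor $\mathscr O_\C\otimes_{\C[s]}-$ is exact and kills no nonzero module. For large $R$, every $\Z$-orbit contains a point at which $\mathcal F_R=\mathcal F$. So $\D M_R$ and $M$ have the same analytification, and therefore $M=\D M_R$. Thus $M$ is holonomic.

Finally, a holonomic module maps naturally to the module constructed from its model. This map is an isomorphism after analytification, hence an isomorphism.
\end{proof}

\begin{proposition}\label{G2}
Analytic models are equivalent to global Stokes structures, compatibly with $\M\mapsto\RH(\M)$.
\end{proposition}
\begin{proof}
Let $(\mathcal F,\M,\iota)$ be a model and $\LL=\RH(\M)$. The sheaf $\mathcal F$ descends to a coherent sheaf $\mathcal N$ on $\C^*_u$. Through $\iota$, bases of $\LL(J_0)$ and $\LL(J_\infty)$ give frames of $\mathcal N$ near $u=0$ and $u=\infty$. GAGA yields a finitely generated module $N$ with $N^{\mathrm{an}}=\mathcal N$ and
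\[\C\conv u\otimes N=\LL(J_0),\qquad\C\conv{u^{-1}}\otimes N=\LL(J_\infty).\]

An element of $\LL_\pm$ is an invariant section of $\mathcal E$ on a half-plane $\pm\re s>R$. Its image under $\iota$ extends uniquely to an invariant section of $\mathcal F$ on $\C$. This section is tempered in both chambers, so it lies in $N$. We obtain a map $\LL\to\Ap\otimes N$ that is bijective on the chambers. It is injective at the two remaining directions, because $\LL_\pm$ injects into $\LL(J_0)$.

Conversely, let $(N,\LL)$ be given. Theorem \ref{main} gives $\M$, functorially in $\LL$, with $\RH(\M)=\LL$. Let $\mathcal F$ be the pull-back of $N^{\mathrm{an}}$ to $\C$. For large $R$, a basis of $\LL_\pm$ continues to a frame of $\mathcal E$ on
\[\Omega_\pm=\{\pm\re s>R\}\cup\{|\im s|>R\}.\]
Define $\iota$ on $\Omega_\pm$ by sending this frame to its image in $N$. Since $\LL\to\Ap\otimes N$ is a map of sheaves and is bijective on the chambers, for large $R$ the two definitions agree and are bijective on $|\im s|>R$. The set $\Omega_+\cup\Omega_-$ is the complement of a square, so we obtain a model.

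Both constructions are functorial. They are mutually inverse, by GAGA and because $\iota$ is determined by its values on $\LL_+$ and $\LL_-$.
\end{proof}

\subsection{Rational difference modules}
For $\LL\in\St(\phi)$, choose bases of $\LL_+$ and $\LL_-$. Expressing the second in terms of the first on the two chambers gives the \emph{connection matrices}
\[C_0\in\GL_r(\C\conv u),\qquad C_\infty\in\GL_r(\C\conv{u^{-1}}).\]

\begin{corollary}\label{rational}
The functor $M\mapsto\RH(K\otimes M)$ on difference modules over $\C(s)$ is fully faithful. Its essential image consists of the $\LL$ for which $C_0$ and $C_\infty$ are the expansions of one matrix $C\in\GL_r(\C(u))$.
\end{corollary}
\begin{proof}
A morphism over $K$ between rational modules is a solution of a rational difference system and is meromorphic near $\infty$. The system continues it meromorphically to $\mathbb P^1$, so it is rational. With Theorem \ref{main}, this gives full faithfulness.

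A basis of a rational module generates a holonomic $\D$-module. For the associated pair $(N,\LL)$, both connection matrices come from a change of basis in $\C(u)\otimes N$. Conversely, given $C$, put $N=\C[u^{\pm1}]^r+C\,\C[u^{\pm1}]^r$. Then $(N,\LL)$ is a global Stokes structure, and Theorem \ref{global} applies.
\end{proof}

\begin{example}
The torsion module $\D/\D(s-z)$ corresponds to $N=\C[u^{\pm1}]/(u-e^{2\pi iz})$ and $\LL=0$.

Next let $M=\D e\subset\C(s)e$, with $\psi e=s^{-1}e$. The invariant section $\Gamma(s)e$ generates $\mathscr O_\C\otimes M$. We find $N=\LL_+=\C[u^{\pm1}]\Gamma(s)e$ and $\LL_-=(1-u)N$.
\end{example}

\section{Proof of the technical result}\label{S5}
We prove Theorem \ref{lift}. Fix an attracting direction $x_0$, put $P=P_{x_0}$, and regard functions on $P$ as functions of a Fatou coordinate $s$. Let $p$ be a positive integer and $\delta=1/(kp)$, so that $|t|^{1/p}\asymp|s|^{-\delta}$.

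Let $\mathcal R\subset\Ot(P)$ be the ring of functions with an asymptotic expansion in $\C\pole{t^{1/p}}$. A matrix in $\GL_r(\mathcal R)$ is \emph{pure of slope $\lambda$} if its expansion lies in $t^\lambda\GL_r(\C\jump{t^{1/p}})$. The notion of an adapted solution matrix makes sense for $A\in\GL_r(\mathcal R)$ and $x\in P$.

\subsection{Embedding in a flow}
\begin{proposition}\label{flow}
Let $B$ be pure of slope $0$, and let $|\alpha|<\pi/2$. For large $R$ there is a bounded holomorphic matrix $C$ on
\[\Pi=\{\re(e^{-i\alpha}s)>R\},\]
with an asymptotic expansion in $\C\jump{t^{1/p}}$, such that every solution of $dZ/ds=CZ$ on $\Pi$ satisfies $Z(s+1)=B(s)Z(s)$.
\end{proposition}
\begin{proof}
Let $B_0$ be the constant term of $B$. Adding $2\pi i$ to a number $c$ changes $\im(ce^{i\alpha})$ by $2\pi\cos\alpha$. So $B_0$ has a logarithm $B_1$ whose eigenvalues satisfy $0\le\im(ce^{i\alpha})<2\pi\cos\alpha$. Put $T=\ad B_1$ and $D=\partial_s-T$. The eigenvalues $\mu$ of $T$ satisfy
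\begin{equation}\label{gap}
|\im(\mu e^{i\alpha})|<2\pi\cos\alpha .
\end{equation}
For holomorphic matrices on $\Pi$, with $R\geq2$ and $\nu\geq0$, we use the norms
\[\|X\|_\nu=\sup_\Pi|s|^\nu|X(s)|,\qquad\|X\|'_\nu=\|X\|_\nu+\|\partial_sX\|_\nu .\]

\emph{Step 1: the equation.}
We look for $C=B_1+X$. The transport of $dZ/ds=CZ$ from $s$ to $s+1$ is $B_0U(s)$. Here $U(s)$ is the value at $\tau=1$ of the solution of
\[\partial_\tau V=\bigl(e^{-\tau T}X(s+\tau)\bigr)V,\qquad V|_{\tau=0}=1.\]
Write the Peano series as $U=1+\Lambda X+Q(X)$, where
\[\Lambda X(s)=\int_0^1e^{-\tau T}X(s+\tau)\,d\tau\]
and $Q$ collects the terms of degree at least two. We must solve
\begin{equation}\label{nonlin}
\Lambda X+Q(X)=b,\qquad b=B_0^{-1}B-1 .
\end{equation}

Differentiating the transport in $s$ gives $DU=(e^{-T}X(s+1))U-UX(s)$. The linear part of this identity is $D\Lambda X=e^{-T}X(s+1)-X(s)$. Subtracting, we get
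\[DQ(X)=\bigl(e^{-T}X(s+1)\bigr)(U-1)-(U-1)X(s).\]
So the derivative of $Q(X)$ is controlled by $X$ alone. Together with the Peano series, this gives
\begin{equation}\label{lip}
\|Q(X)-Q(X')\|'_{\nu+\delta}\le c\,(\|X\|_\delta+\|X'\|_\delta)\,\|X-X'\|_\nu .
\end{equation}
The constant $c$ depends on $\nu$ and on a bound for $\|X\|_0$ and $\|X'\|_0$, but not on $R$.

\emph{Step 2: the inverse of $\Lambda$.}
Let $\gamma$ be the line $\frac12+ie^{i\alpha}\mathbb R$, oriented upwards, and let $\kappa(\zeta)=\pi^2/\sin^2\pi\zeta$. Note that $\Pi+\gamma\subset\Pi$. Put
\[
Sf(s)=-Df(s)+\frac1{2\pi i}\int_\gamma e^{-\zeta T}f(s+\zeta)\,\kappa(\zeta)\,d\zeta .
\]
By \eqref{gap}, the kernel $e^{-\zeta T}\kappa(\zeta)$ decays exponentially along $\gamma$. Since $|s|\le|s+\zeta|(1+|\zeta|)$, we obtain
\begin{equation}\label{Sbound}
\|Sf\|_\nu\le c_\nu\|f\|'_\nu ,
\end{equation}
with $c_\nu$ independent of $R$.

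We claim that $\Lambda Sf=f$ if $\|f\|'_0<\infty$, and that $S\Lambda f=f$ if $\|f\|_0<\infty$. Put $g=e^{-sT}f$, and let $h$ be a primitive of $g$ on $\Pi$. After applying $e^{-sT}$, both $\Lambda Sf$ and $S\Lambda f$ become
\[
g(s)-g(s+1)+\frac1{2\pi i}\int_\gamma\bigl(h(s+\zeta+1)-h(s+\zeta)\bigr)\kappa(\zeta)\,d\zeta .
\]
As $\kappa$ is periodic, the integral is that of $h(s+\zeta)\kappa(\zeta)$ over $\gamma+1$ minus that over $\gamma$. By \eqref{gap}, the integrand decays exponentially between these lines. Its only pole there is $\zeta=1$, with residue $h'(s+1)=g(s+1)$. The total is therefore $g(s)$, which proves the claim.

\emph{Step 3: existence.}
There is $\beta>0$ with $\|b\|'_\delta\le\beta$ for all large $R$. Consider the map $X\mapsto S(b-Q(X))$ on the ball $\|X\|_\delta\le2c_\delta\beta$. We have $\|\cdot\|'_\delta\le R^{-\delta}\|\cdot\|'_{2\delta}$. So by \eqref{lip} and \eqref{Sbound}, this map is a contraction of the ball when $R$ is large. Its fixed point $X$ solves \eqref{nonlin}.

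\emph{Step 4: the expansion.}
The derivation $\partial_s=(ds/dt)^{-1}\partial_t$ preserves $\mathcal R$ and raises the order in $t$ by at least $k$. By Taylor's formula, $t(s+\tau)$ has an expansion $t(1+O(t^k))$ in powers of $t=t(s)$, uniformly for $0\le\tau\le1$. Hence, if $X'$ is a polynomial in $t^{1/p}$ without constant term, then $\Lambda X'+Q(X')$ has entries in $\mathcal R$.

Adding $Ht^{n/p}$ to $X'$ leaves the terms of order less than $n/p$ of this matrix unchanged. It adds $\int_0^1e^{-\tau T}H\,d\tau$ to the coefficient of $t^{n/p}$. The operator $\int_0^1e^{-\tau T}d\tau$ is invertible, since \eqref{gap} excludes the eigenvalues $\mu\in2\pi i\Z\setminus\{0\}$. By induction there are such polynomials $X_n$, each obtained from the previous one by adding one term, for which
\[\varepsilon_n=b-\Lambda X_n-Q(X_n)\quad\text{satisfies}\quad\|\varepsilon_n\|'_{n\delta}<\infty .\]

By Step 2,
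\[X-X_n=S\bigl(\varepsilon_n-Q(X)+Q(X_n)\bigr).\]
If $\|X-X_n\|_{j\delta}<\infty$ and $j<n$, then \eqref{lip} and \eqref{Sbound} give $\|X-X_n\|_{(j+1)\delta}<\infty$. Starting from $j=1$, we conclude that $X-X_n=O(t^{n/p})$ for every $n$.
\end{proof}

\subsection{The pure case}
We recall the Hukuhara--Turrittin theorem for coefficients with asymptotic expansions \cite[Theorem 19.1]{Wa}. Suppose that a matrix $C'$ has an expansion in $\C\pole{t^{1/p}}$ on a sector around $x$. Then $dZ/dt=C'Z$ has a fundamental matrix $F\diag(e^{q_j})$ near $x$, where $F\in\GL_r(\A^{\leqslant0}_x)$ and the $q_j$ are polynomials in a fractional power of $t^{-1}$.

\begin{proposition}\label{pure}
If $B$ is pure, then for every $x\in P$ the equation $\phi^*y=By$ has a solution matrix adapted at $x$.
\end{proposition}
\begin{proof}
Let $\lambda$ be the slope. By Lemma \ref{E}(1) and (2), the substitution $y=E_{\lambda\ell}z$ reduces us to $\lambda=0$.

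Let $x$ be the direction $\arg s=\theta$, and apply Proposition \ref{flow} with $\alpha=\theta/2$. Then $\Pi$ contains sectors around $x$ and around $x_0$. The Hukuhara--Turrittin theorem, applied to $C'=(ds/dt)C$, gives a fundamental matrix $Z=F\diag(e^{q_j})$ near $x$. It extends to $\Pi$ and satisfies $Z(s+1)=B(s)Z(s)$ there.

Since $C$ is bounded, $Z^{\pm1}=O(e^{c|s|})$ on $\Pi$. Hence $\re q_j=O(|t|^{-k})$ on an open sector, so $q_j$ has degree at most $k$. Thus $q_j$ defines a section $\fa_j$ of $\I$, and $e^{q_j}/E_{\fa_j}$ is a unit of $\A^{\leqslant0}_x$.

Finally, a point $s$ on a vertical half-strip is moved into $\Pi$ by $O(|s|)$ steps $s\mapsto s+1$, and $B^{\pm1}$ are bounded along the way. So $Z^{\pm1}$ are tempered in both chambers.
\end{proof}

\subsection{Separation of slopes}
Let $A\in\GL_r(K)$. We use the slope decomposition of difference modules over a complete field with an isometric automorphism \cite[\S14.4]{Ke}. In our setting it says that there are $p$ and $\widehat G\in\GL_r(\C\pole{t^{1/p}})$ such that
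\begin{equation}\label{slopes}
\widehat G[A]=\diag\bigl(t^{\lambda_1}\widehat B_1,\dots,t^{\lambda_m}\widehat B_m\bigr),\qquad\lambda_1>\dots>\lambda_m .
\end{equation}
Here $\lambda_j\in p^{-1}\Z$, and $\widehat B_j$ is invertible over $\C\jump{t^{1/p}}$.

For a matrix with expansion \eqref{slopes}, we write $A_{11},A_{12},A_{21},A_{22}$ for its blocks when the first summand is separated from the others. Then $A_{12}$ and $A_{21}$ are flat, and
\begin{equation}\label{dom}
|A_{11}|\,|A_{22}^{-1}|=O(|t|^{\lambda_1-\lambda_2})=O(|s|^{-\delta}).
\end{equation}

\begin{lemma}\label{tri}
There is $G\in\GL_r(\mathcal R)$, with expansion $\widehat G$, such that $G[A]$ is block upper triangular.
\end{lemma}
\begin{proof}
By the Borel--Ritt theorem, we can lift $\widehat G$ to $\GL_r(\mathcal R)$. After this change of basis, $A$ has the expansion \eqref{slopes}. The further change $\left(\begin{smallmatrix}1&0\\X&1\end{smallmatrix}\right)$ kills the lower left block exactly when
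\[
X(s)=A_{22}(s)^{-1}\Bigl(X(s+1)\bigl(A_{11}(s)+A_{12}(s)X(s)\bigr)-A_{21}(s)\Bigr).
\]

Fix $\epsilon>0$, and let $\Omega=\{|\arg(s-R)|<\pi-\epsilon\}$. This set is stable under $s\mapsto s+1$. By \eqref{dom}, for large $R$ the right-hand side is a contraction of the unit ball of bounded holomorphic matrices on $\Omega$. Its fixed point satisfies
\[|X(s)|\le c|s|^{-\delta}|X(s+1)|+|A_{22}(s)^{-1}A_{21}(s)|.\]
The last term is flat, so iterating this inequality shows that $X$ is flat.

By uniqueness, the fixed points for different $\epsilon$ and $R$ agree. They define a flat matrix on $P$. The new matrix again has the expansion \eqref{slopes}, and we continue by induction with its lower right block.
\end{proof}

\subsection{Directions in a chamber}
Let $x$ lie in a chamber $J$, with attracting end $x_0$ and repelling end $x_1$. Let $G_0$ be the matrix given by Lemma \ref{tri} on $P_{x_0}$.

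Apply the same lemma to $\phi^{-1}$ on $P_{x_1}$, using the same branch of $t^{1/p}$ on $J$. The slopes change sign, so the order of the blocks is reversed. We obtain $G_1$, with expansion $\widehat G$, such that $G_1[A]$ is block lower triangular.

On $J$ the matrix $G_0^{-1}G_1$ is the identity plus a flat matrix. So it has a Gauss factorization $G_0^{-1}G_1=H_+H_-$, where $H_+$ is block upper unipotent, $H_-$ is block lower triangular, and $H_\pm-1$ are flat. Put
\[G=G_0H_+=G_1H_-^{-1}\in\GL_r(\A^{\leqslant0}(J)).\]
Then $G[A]$ is both block upper triangular and block lower triangular. Its diagonal blocks are those of $G_0[A]$, which are pure.

Let $Y_1,\dots,Y_m$ be the solution matrices that Proposition \ref{pure} gives for these blocks at $x$. The matrices $G^{\pm1}$ are moderate on all of $J$, and in particular tempered. Hence $G\diag(Y_1,\dots,Y_m)$ is adapted at $x$.

\subsection{Horizontal directions}
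\begin{lemma}\label{sum}
Let $g$ be holomorphic on $\re s>R$. Let $a>R+1$, and suppose that $g=O(e^{c|s|})$ on $|\re s-a|\le\frac14$. Then $W(s+1)-W(s)=g(s)$ has a holomorphic solution on $\re s>a-\frac14$ that is $O(e^{c'|s|})$ on $a\le\re s\le a+1$, for some $c'$.
\end{lemma}
\begin{proof}
Let $\omega(s)=\cos^{2n}\pi(s-a)$, where $2\pi n>c$. This function is periodic, and $g/\omega$ is holomorphic and decays exponentially on $|\re s-a|\le\frac14$. For $|b-a|\le\frac14$ and $b<\re s<b+1$, put
\[
W(s)=\frac{\omega(s)}{2i}\int_{b-i\infty}^{b+i\infty}\frac{g(\zeta)}{\omega(\zeta)}\cot\pi(\zeta-s)\,d\zeta .
\]
By Cauchy's theorem, $W(s)$ does not depend on $b$. So $W$ is holomorphic for $a-\frac14<\re s<a+\frac54$.

If $|\re s-a|<\frac14$, the lines that define $W(s)$ and $W(s+1)$ lie to the left and to the right of $s$. The residue at $\zeta=s$ gives $W(s+1)-W(s)=g(s)$. This equation then extends $W$ to the right.

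If $a\le\re s\le a+1$, we can choose $b=a\pm\frac14$ with $\frac14\le\re s-b\le\frac34$. The cotangent is then bounded, so $W=O(e^{2\pi n|s|})$.
\end{proof}

It remains to prove Theorem \ref{lift} at a horizontal direction. After replacing $\phi$ by $\phi^{-1}$ if necessary, we may assume that this direction is $x_0$. By Lemma \ref{tri}, it suffices to treat a block upper triangular $A\in\GL_r(\mathcal R)$ with expansion \eqref{slopes}. We use induction on $m$. The case $m=1$ is Proposition \ref{pure}.

Let $m>1$, and let $Y_1$ and $Y_2$ be solution matrices for $A_{11}$ and $A_{22}$ that are adapted at $x_0$. They are holomorphic and invertible on a right half-plane. Apply Lemma \ref{sum}, with $a$ large, to the entries of
\[g(s)=Y_1(s+1)^{-1}A_{12}(s)Y_2(s),\]
which are tempered in both chambers. With $X=Y_1WY_2^{-1}$, the matrix
\[
Y=\begin{pmatrix}Y_1&Y_1W\\0&Y_2\end{pmatrix}
=\begin{pmatrix}1&X\\0&1\end{pmatrix}\begin{pmatrix}Y_1&0\\0&Y_2\end{pmatrix}
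\]
solves \eqref{eq}. The matrices $X$ and $Y^{\pm1}$ are $O(e^{c|\im s|})$ on the strip $a\le\re s\le a+1$, for some $c$. In particular $Y^{\pm1}$ are tempered.

We must still show that $X$ is moderate at $x_0$. It satisfies
\[X(s+1)=\bigl(A_{11}(s)X(s)+A_{12}(s)\bigr)A_{22}(s)^{-1}.\]
By \eqref{dom} and the flatness of $A_{12}$, if $a$ is large then $|X(s+1)|\le\frac12|X(s)|+1$ for $\re s\ge a$. Therefore
\[|X(s)|\le2+c''\,2^{-\re s}e^{c|\im s|}\qquad(\re s\geq a).\]
So $X$ is bounded on a narrow sector around the positive real axis. Hence $Y$ is adapted at $x_0$, and Theorem \ref{lift} is proved.\qed

\begin{thebibliography}{KMRR}
\bibitem[Bi]{Bi} G. D. Birkhoff, \emph{The generalized Riemann problem for linear differential equations and the allied problems for linear difference and $q$-difference equations}, Proc. Amer. Acad. Arts Sci. 49 (1913), 521--568.
\bibitem[BT]{BT} G. D. Birkhoff and W. J. Trjitzinsky, \emph{Analytic theory of singular difference equations}, Acta Math. 60 (1933), 1--89.
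\bibitem[BP]{BP} T. Bridgeland and M. van der Put, \emph{Riemann--Hilbert for linear $q$-difference equations}, arXiv:2612.33045.
\bibitem[DMR]{DMR} P. Deligne, B. Malgrange and J.-P. Ramis, \emph{Singularit\'es irr\'eguli\`eres}, Documents Math. 5, Soc. Math. France, 2007.
\bibitem[Ec]{Ec} J. \'Ecalle, \emph{Les fonctions r\'esurgentes, II}, Publ. Math. Orsay, 1981.
\bibitem[HC]{HC} M. Herrad\'on Cueto, \emph{The local information of difference equations}, arXiv:1803.08611.
\bibitem[IY]{IY} Yu. Ilyashenko and S. Yakovenko, \emph{Lectures on analytic differential equations}, Grad. Stud. Math. 86, Amer. Math. Soc., 2008.
\bibitem[Im]{Im} G. K. Immink, \emph{Reduction to canonical forms and the Stokes phenomenon in the theory of linear difference equations}, SIAM J. Math. Anal. 22 (1991), 238--259.
\bibitem[Ke]{Ke} K. S. Kedlaya, \emph{$p$-adic differential equations}, Cambridge Univ. Press, 2010.
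\bibitem[KMRR]{KMRR} M. Klime\v s, P. Marde\v si\'c, G. Radunovi\'c and M. Resman, \emph{Reading analytic invariants of parabolic diffeomorphisms from their orbits}, arXiv:2112.14324.
\bibitem[Ma]{Ma} B. Malgrange, \emph{Remarques sur les \'equations diff\'erentielles \`a points singuliers irr\'eguliers}, Lecture Notes in Math. 712, Springer, 1979, 77--86.
\bibitem[Mo]{Mo} T. Mochizuki, \emph{Periodic monopoles and difference modules}, Lecture Notes in Math. 2300, Springer, 2022.
\bibitem[PR]{PR} M. van der Put and M. Reversat, \emph{Galois theory of $q$-difference equations}, Ann. Fac. Sci. Toulouse Math. 16 (2007), 665--718.
\bibitem[PS]{PS} M. van der Put and M. F. Singer, \emph{Galois theory of difference equations}, Lecture Notes in Math. 1666, Springer, 1997.
\bibitem[RSZ]{RSZ} J.-P. Ramis, J. Sauloy and C. Zhang, \emph{Local analytic classification of $q$-difference equations}, Ast\'erisque 355 (2013).
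\bibitem[Sh1]{Sh1} Y. Shamoto, \emph{Stokes structure of mild difference modules}, arXiv:2212.10753.
\bibitem[Sh2]{Sh2} Y. Shamoto, \emph{Stokes structure of wild difference modules}, arXiv:2604.04449.
\bibitem[Si]{Si} Y. Sibuya, \emph{Linear differential equations in the complex domain: problems of analytic continuation}, Transl. Math. Monogr. 82, Amer. Math. Soc., 1990.
\bibitem[Vo]{Vo} S. M. Voronin, \emph{Analytic classification of germs of conformal mappings $(\C,0)\to(\C,0)$ with identity linear part}, Funct. Anal. Appl. 15 (1981), 1--13.
\bibitem[Wa]{Wa} W. Wasow, \emph{Asymptotic expansions for ordinary differential equations}, Interscience, 1965.
\end{thebibliography}
\end{document}
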